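\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathbb{D}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\dA}{\,\mathrm{d}A}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\ol}{\overline}

\title[The sharp constant in Astala's theorem]{The sharp constant\\ in Astala's area distortion theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

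\begin{document}

\begin{abstract}
Let $f$ be a $K$-quasiconformal map of the plane, conformal outside the unit disk $\D$, with $f(z)=z+O(1/z)$. We show that
$|f(E)|\le K\bigl(\frac{\pi}{K+1}\bigr)^{1-\frac1K}|E|^{\frac1K}$
for every measurable $E\subset\D$. This is the best constant in Astala's theorem under the hydrodynamic normalisation, and we find the supremum of $|f(E)|$ for every prescribed value of $|E|$. The proof integrates an infinitesimal inequality along a Beltrami path that moves at different speeds on $E$ and on its complement. A second path gives an area bound for unbounded distortion, including the endpoint estimate $|f(E)|\lesssim\log^{-p}(1/|E|)$ when the distortion function $K_f$ satisfies $\ee^{pK_f}\in L^1(\D)$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Main results}\label{subsec:result}
Write $\D$ for the unit disk and $|E|$ for the area of a set $E$. A homeomorphism $f$ of $\C$ is \emph{principal} if it is holomorphic near $\infty$ and $f(z)=z+O(1/z)$ there. For $K\ge1$, let $\Sigma_K$ consist of the principal $K$-quasiconformal maps that are conformal outside $\ol\D$. Astala's theorem \cite{Ast} says that
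\begin{equation}\label{eq:C}
C(K)=\sup\left\{\frac{|f(E)|}{\pi^{1-\frac1K}|E|^{\frac1K}}:\ f\in\Sigma_K,\ E\subset\D,\ |E|>0\right\}
\end{equation}
is finite. The standard bound is $C(K)\le K$, due to Eremenko and Hamilton \cite{EH}. It is the product of two sharp estimates, but it turns out not to be sharp for any $K>1$. We determine $C(K)$ by solving the extremal problem for each value of $|E|$. Put
\begin{equation}\label{eq:Lambda}
\Lambda_K(x)=
\begin{cases}
\dfrac{K}{K+1}\bigl((K+1)x\bigr)^{\frac1K}, & 0\le x\le\dfrac1{K+1},\\[10pt]
1-\dfrac1{K+1}\Bigl(\dfrac{K+1}{K}(1-x)\Bigr)^{K}, & \dfrac1{K+1}\le x\le1.
\end{cases}
\end{equation}

\begin{theorem}[Main theorem]\label{thm:main}
Let $K\ge1$ and $f\in\Sigma_K$. For every measurable $E\subset\D$,
\begin{equation}\label{eq:main}
|f(E)|\le K\Bigl(\frac{\pi}{K+1}\Bigr)^{1-\frac1K}|E|^{\frac1K}.
\end{equation}
More precisely, for $0\le x\le1$,
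\begin{equation}\label{eq:profile}
\sup\bigl\{|f(E)|:\ f\in\Sigma_K,\ E\subset\D,\ |E|=\pi x\bigr\}=\pi\Lambda_K(x),
\end{equation}
and the supremum is unchanged if $f$ is required to be the identity outside $\D$. In particular, $C(K)=K(K+1)^{\frac1K-1}$.
\end{theorem}

Thus $C(K)$ is bounded, and it tends to $1$ both as $K\to1$ and as $K\to\infty$.

The method also applies when the distortion function $K_f=|Df|^2/J_f$ is unbounded. Let $\KK:\C\to[1,\infty)$ be integrable on $\D$ and equal to $1$ outside $\D$. Denote by $\Pc(\KK)$ the class of homeomorphisms of $\C$ that are locally uniform limits of principal quasiconformal maps $f_n$ with $K_{f_n}\le\KK$ a.e. For these maps, $|f(E)|$ means outer measure.

\begin{theorem}\label{thm:general}
For $f\in\Pc(\KK)$ and measurable $E\subset\D$,
\begin{equation}\label{eq:general}
|f(E)|\le2\ee\,\exp\int_1^\infty\log\Bigl(|E|+\frac1t\int_{\{\KK>t\}}\KK\dA\Bigr)\frac{\dd t}{t^2}.
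\end{equation}
\end{theorem}

Under a mild condition on the distribution of $\KK$, this shows that radial maps are extremal up to a constant factor (Proposition~\ref{prop:tails}). For exponentially integrable distortion we obtain the endpoint of the area distortion theorem of David and of Astala, Gill, Rohde and Saksman.

\begin{corollary}\label{cor:david}
Let $f$ be the principal solution of $f_{\bar z}=\mu f_z$, where $\mu=0$ outside $\D$ and $|\mu|<1$. Suppose that $\KK=\frac{1+|\mu|}{1-|\mu|}$ satisfies $M=\int_\D\ee^{p\KK}\dA<\infty$ for some $p>0$. Then
\begin{equation}\label{eq:david}
|f(E)|\le C_p\,M\Bigl(\log\frac{M}{|E|}\Bigr)^{-p},\qquad C_p=2\ee\Bigl(2+\frac1p\Bigr)\Bigl(\frac p\ee\Bigr)^p,
\end{equation}
for every $E\subset\D$ of positive measure. The rate of decay as $|E|\to0$ is optimal.
\end{corollary}

\begin{corollary}\label{cor:regularity}
Let $f:\Omega\to\C$ be a mapping of finite distortion with $\ee^{pK_f}\in L^1_{\mathrm{loc}}(\Omega)$, $p>0$. For every $\varepsilon>0$, the functions
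\begin{equation}\label{eq:regularity}
\frac{|Df|^2K_f^{\,p-1}}{\log^{1+\varepsilon}(\ee+K_f)}
\qquad\text{and}\qquad
\frac{|Df|^2\log^{p-1}(\ee+|Df|)}{\bigl(\log\log(10+|Df|)\bigr)^{1+\varepsilon}}
\end{equation}
are locally integrable. Both conclusions can fail for $\varepsilon=0$.
\end{corollary}

\subsection{Previous results}
Gehring and Reich \cite{GR} conjectured the exponent $1/K$, and Astala \cite{Ast} proved it. Eremenko and Hamilton \cite[Thm.~1]{EH} found the best constants for $f\in\Sigma_K$ in two special cases. If $\mu_f=0$ on $E$, then $|f(E)|\le\pi^{1-1/K}|E|^{1/K}$. If $\mu_f=0$ off $E$, then $|f(E)|\le K|E|$, an estimate that goes back to \cite{GR}. Factoring a general map gives $C(K)\le K$; see also \cite[Thm.~13.1.4]{AIM}. Taking the two factors in the opposite order gives $K^{1/K}$. Table~\ref{tab:comparison} compares these values with ours. The constant depends on the normalisation, and we do not determine it for self-maps of $\D$ that are only required to fix the origin.

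\begin{table}[ht]
\centering\small
\caption{Constants $C$ in $|f(E)|\le C\pi^{1-\frac1K}|E|^{\frac1K}$ for $f\in\Sigma_K$.}\label{tab:comparison}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
Result & Sets & Constant $C$\\
\midrule
Astala \cite{Ast} & all $E\subset\D$ & finite\\
Eremenko--Hamilton \cite{EH} & $\mu_f=0$ on $E$ & $1$ (sharp)\\
Eremenko--Hamilton \cite{EH} & all $E\subset\D$ & $K$\\
The same, with the factors reversed & all $E\subset\D$ & $K^{\frac1K}$\\
Theorem~\ref{thm:main} & all $E\subset\D$ & $K^{\frac1K}\bigl(\frac{K}{K+1}\bigr)^{1-\frac1K}$ (sharp)\\
\bottomrule
\end{tabular}
\end{table}

Astala and Nesi \cite{AN} proved weighted area estimates, and Astala, Iwaniec, Prause and Saksman \cite{AIPS} obtained sharp bounds for Burkholder integrals and for $L^p$ norms of $Df$. Recently Guerra \cite{Gue} proved that the Burkholder--\v Sver\'ak function is quasiconvex on symmetric matrices. Agazzi et al.\ \cite{Aga} proved this on all matrices, and so found the $L^p$ norm of the Beurling transform. These two papers do not address \eqref{eq:C}. One of our lemmas is an instance of their inequality (Remark~\ref{rem:L}), and we prove it directly.

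David \cite{Dav} showed that exponentially integrable distortion leads to logarithmic area distortion. Astala, Gill, Rohde and Saksman \cite[Thm.~5.1]{AGRS} obtained the rate $\log^{-\beta}(1/|E|)$ for every $\beta<p$, in their solution of the planar Iwaniec--Sbordone conjecture. Hirviniemi, Prause and Saksman \cite{HPS} studied the borderline. They proved estimates of the form \eqref{eq:regularity} with larger exponents in place of $1+\varepsilon$, for instance $4+\varepsilon$ when $p=1$, and reached $1+\varepsilon$ for radial maps. Corollaries~\ref{cor:david} and~\ref{cor:regularity} close both gaps. For subexponential distortion, see \cite{CK,Gil}.

\subsection{Strategy of the proof}
We follow the scheme by which Gao \cite{Gao}, building on Semenov's quasiconformal flows, found the sharp constant in Mori's theorem. One proves an inequality for the initial velocity of a Beltrami path, applies it in the image plane at each time, and obtains a monotone quantity. The use of such paths for area, and the resulting link with the Beurling transform $S$ of a characteristic function, are due to Gehring and Reich \cite{GR}. The main new point here is the choice of the path.

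\smallskip\noindent\emph{Reduction to an infinitesimal bound (Section~\ref{sec:reduction}).}
Nearly extremal maps are radial outside a disk and finely layered inside it. The set $E$ consists of layers that fill the proportion $\frac1{K+1}$ of this disk and are stretched by the factor $K$. The other layers are compressed by the factor $K$. If these two factors are replaced by $K'$ and $K''$, the layered disk stays round exactly when
\begin{equation}\label{eq:round}
\frac{K'}{K+1}+\frac{K}{(K+1)K''}=1.
\end{equation}
The usual path $t\mu_f$ has $K'=K''$ and violates \eqref{eq:round} at all intermediate times. We use instead
\[
K'=K+1-\frac1\tau\ \text{ on }E,\qquad K''=K\tau\ \text{ off }E,\qquad \frac1K\le\tau\le1.
\]
This calls for a sharp bound on the integral of $|S\chi_E|$ with an arbitrary relative weight on $E$, which is Theorem~\ref{thm:kernel}.

\smallskip\noindent\emph{The infinitesimal bound (Sections~\ref{sec:bounds} and~\ref{sec:kernel}).}
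Partial balayage \cite{GS} spreads $\chi_E$ to a density $t\chi_F$ without changing its Beurling transform outside $F$. The $L^2$ isometry then bounds a truncated energy of $S\chi_E$. Ouyang, Spector and Stockdale \cite{OSS} used an obstacle problem in this way for the weak type inequality for Riesz transforms. We integrate the truncated bounds in $t$, and remove the region where $f$ is conformal by the mean value inequality.

\smallskip\noindent\emph{Unbounded distortion (Section~\ref{sec:unbounded}).}
Theorem~\ref{thm:general} comes from the path whose distortion at time $\tau$ is $\max\{1,\tau K_f\}$. Along it, the points of largest distortion are deformed first.

\section{Preliminaries}

The facts on quasiconformal maps and the Beurling transform recalled here can be found in \cite[Chs.~2--5]{AIM}. We write $B_r=\{|z|<r\}$.

\subsection{Quasiconformal mappings}\label{subsec:qc}
We use the notation $|Df|=|f_z|+|f_{\bar z}|$, $J_f=|f_z|^2-|f_{\bar z}|^2$ and $\mu_f=f_{\bar z}/f_z$, so that $K_f=\frac{1+|\mu_f|}{1-|\mu_f|}$. Where $Df=0$ we set $\mu_f=0$ and $K_f=1$. A map $f\in W^{1,1}_{\mathrm{loc}}$ has \emph{finite distortion} if $J_f\in L^1_{\mathrm{loc}}$ and $|\mu_f|<1$ a.e. It is \emph{$K$-quasiconformal} if it is a homeomorphism in $W^{1,2}_{\mathrm{loc}}$ with $|\mu_f|\le\frac{K-1}{K+1}$ a.e.

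If $f$ is $K$-quasiconformal, then so is $f^{-1}$. Moreover $J_f>0$ a.e.\ and $|f(E)|=\int_EJ_f\dA$. Composition with a quasiconformal map of $\C$ preserves the class of $v\in W^{1,2}_{\mathrm{loc}}(\C)$ with $Dv\in L^2(\C)$, and the chain rule holds a.e.

We call a compact set $X$ \emph{normalised} if $\C\setminus X=\psi(\{|z|>1\})$ for a conformal map $\psi(z)=z+O(1/z)$. The area theorem gives
\begin{equation}\label{eq:area-theorem}
\bigl|\C\setminus\psi(\{|z|>R\})\bigr|\le\pi R^2\qquad(R\ge1).
\end{equation}
If $X$ is normalised and $f$ is principal and conformal outside $X$, then $f(X)$ is normalised, by means of $f\circ\psi$.

\subsection{The Beltrami equation}\label{subsec:beltrami}
The Beurling transform
\[
Sh(z)=-\frac1\pi\,\mathrm{p.v.}\!\int_\C\frac{h(w)}{(z-w)^2}\dA(w)
\]
is an isometry of $L^2(\C)$. It satisfies $\int g\,Sh\dA=\int h\,Sg\dA$, and $S(v_{\bar z})=v_z$ whenever $Dv\in L^2(\C)$. If $\mu$ has compact support and $\|\mu\|_\infty<1$, there is a unique principal quasiconformal map $f$ with $\mu_f=\mu$, and
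\begin{equation}\label{eq:principal}
f_{\bar z}=h,\qquad f_z=1+Sh,\qquad h=(I-\mu S)^{-1}\mu.
\end{equation}
The next lemma is the classical variation formula, in a form that allows paths that are only Lipschitz.

\begin{lemma}[Variation of area]\label{lem:variation}
Let $\tau\mapsto\mu_\tau$ be a Lipschitz map from a compact interval to $L^\infty(\C)$. Suppose that all $\mu_\tau$ vanish outside a fixed disk and that $\sup_\tau\|\mu_\tau\|_\infty<1$. Let $f_\tau$ be the principal solutions, let $E$ be bounded and measurable, and put $a(\tau)=|f_\tau(E)|$. Then $a$ is Lipschitz. At every $\tau$ for which $\dot\mu_\tau(z)=\partial_\tau\mu_\tau(z)$ exists for a.e.\ $z$,
\begin{equation}\label{eq:variation}
a'(\tau)=2\re\int_\C\nu_\tau\,S\chi_{f_\tau(E)}\dA,\qquad
\nu_\tau\circ f_\tau=\frac{\dot\mu_\tau}{1-|\mu_\tau|^2}\,\frac{(f_\tau)_z}{\ol{(f_\tau)_z}}.
\end{equation}
\end{lemma}

\begin{proof}
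Put $h_\tau=(f_\tau)_{\bar z}$. Since $h_\tau=\mu_\tau(1+Sh_\tau)$,
\[
h_s-h_\tau=(I-\mu_sS)^{-1}\bigl[(\mu_s-\mu_\tau)(f_\tau)_z\bigr].
\]
The inverse operators are uniformly bounded on $L^2$ and depend continuously on $s$ in operator norm. Hence $\tau\mapsto h_\tau$ is Lipschitz in $L^2$, and so $a(\tau)=\int_E(|1+Sh_\tau|^2-|h_\tau|^2)\dA$ is Lipschitz.

Fix $\tau$ as in the statement and omit it from the notation. By dominated convergence, the derivative $\dot h$ exists in $L^2$, and $\dot h-\mu S\dot h=\dot\mu f_z$. Let $g$ be the Cauchy transform of the compactly supported function $\dot h$, so that $g_{\bar z}=\dot h$ and $g_z=S\dot h$. Put $v=g\circ f^{-1}$. Then $Dv\in L^2(\C)$, and, with the derivatives of $v$ evaluated at $w=f(z)$,
\[
g_z=v_wf_z+v_{\bar w}\ol{f_{\bar z}},\qquad g_{\bar z}=v_wf_{\bar z}+v_{\bar w}\ol{f_z}.
\]
It follows that
\[
\dot\mu f_z=g_{\bar z}-\mu g_z=v_{\bar w}(1-|\mu|^2)\ol{f_z},\qquad
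\ol{f_z}\,g_z-\ol{f_{\bar z}}\,g_{\bar z}=v_wJ_f.
\]
The first identity gives $v_{\bar w}=\nu$, and hence $v_w=S\nu$. The second gives
\[
a'=2\re\int_E\bigl(\ol{f_z}\,g_z-\ol{f_{\bar z}}\,g_{\bar z}\bigr)\dA=2\re\int_{f(E)}S\nu\dA.
\]
The symmetry of $S$ now yields \eqref{eq:variation}.
\end{proof}

If $k_\tau=\frac{K_\tau-1}{K_\tau+1}$ with $K_\tau\ge1$, then
\begin{equation}\label{eq:speed}
\frac{2\dot k_\tau}{1-k_\tau^2}=\frac{\dot K_\tau}{K_\tau}.
\end{equation}
The following theorem is needed only for Corollaries~\ref{cor:david} and~\ref{cor:regularity}.

\begin{theorem}[David \cite{Dav}, Iwaniec--Martin \cite{IM}; see {\cite[Thm.~1.3]{AGRS}}]\label{thm:david}
Let $\mu$ and $\KK$ be as in Corollary~\ref{cor:david}. The equation $f_{\bar z}=\mu f_z$ has a unique principal solution $f\in W^{1,1}_{\mathrm{loc}}(\C)$. It is a locally uniform limit of principal solutions with truncated coefficients, so $f\in\Pc(\KK)$. Every mapping of finite distortion that solves the equation in $\D$ has the form $\varphi\circ f$ with $\varphi$ holomorphic in $f(\D)$.
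\end{theorem}

\subsection{The obstacle problem}
We use existence and regularity for the zero obstacle.

\begin{theorem}[{\cite[Ch.~II, \S6 and Ch.~IV, \S2]{KS}}]\label{thm:obstacle}
Let $B$ be a disk and let $q\in L^\infty(B)$ be real. There is a nonnegative $u\in W^{2,2}(B)\cap W^{1,2}_0(B)$ such that $\Delta u\le q$ a.e.\ in $B$, with equality a.e.\ on $\{u>0\}$.
\end{theorem}

Recall also that the first and second derivatives of a $W^{2,2}$ function vanish a.e.\ on its zero set.

\section{The infinitesimal bound and the proof of the main theorem}\label{sec:reduction}

\subsection{Infinitesimal bound}

\begin{theorem}[Infinitesimal bound]\label{thm:kernel}
Let $X$ be a normalised compact set and let $E\subset X$ have positive measure. For $\gamma>0$ put $\theta=\frac1{1+\gamma}$. Then
\begin{equation}\label{eq:kernel}
\gamma\int_E|S\chi_E|\dA+\int_{X\setminus E}|S\chi_E|\dA\le|E|\Bigl(\log\frac{\pi\theta}{|E|}+\gamma\Bigr).
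\end{equation}
\end{theorem}

The proof occupies Sections~\ref{sec:bounds} and~\ref{sec:kernel}. In this section we deduce the main theorem from it.

\subsection{Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:kernel}}
The class $\Sigma_1$ contains only the identity, and $\Lambda_1(x)=x$, so let $K>1$. We first prove a slightly more general form of \eqref{eq:main}. Let $X$ be normalised, let $f$ be a principal $K$-quasiconformal map that is conformal outside $X$, and let $E\subset X$ be measurable. We claim that
\begin{equation}\label{eq:claim}
\frac{K+1}{K}\,\frac{|f(E)|}{\pi}\le\Bigl((K+1)\frac{|E|}{\pi}\Bigr)^{\frac1K}.
\end{equation}
We may assume $|E|>0$. Put $k=\frac{K-1}{K+1}$, and for $\frac1K\le\tau\le1$ define
\begin{equation}\label{eq:path}
K_\tau(z)=\begin{cases}K+1-\frac1\tau,&z\in E,\\ K\tau,&z\notin E,\end{cases}
\qquad k_\tau=\frac{K_\tau-1}{K_\tau+1},\qquad \mu_\tau=\frac{k_\tau}{k}\,\mu_f.
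\end{equation}
Both values of $K_\tau$ increase smoothly from $1$ to $K$. Thus the principal solutions satisfy $f_{1/K}=\mathrm{id}$ and $f_1=f$. Each $f_\tau$ is conformal outside $X$, so $f_\tau(X)$ is normalised. Set
\[
\gamma(\tau)=\frac1{(K+1)\tau-1}>0,\qquad
\theta(\tau)=\frac1{1+\gamma(\tau)}=1-\frac1{(K+1)\tau}.
\]
Then
\begin{equation}\label{eq:theta}
\frac{\tau\theta'}{\theta}=\frac{1-\theta}{\theta}=\gamma,\qquad
\theta\Bigl(\frac1K\Bigr)=\frac1{K+1},\qquad\theta(1)=\frac K{K+1}.
\end{equation}

Since $|\mu_f|\le k$, equations \eqref{eq:variation} and \eqref{eq:speed} give $2|\nu_\tau|\circ f_\tau\le\dot K_\tau/K_\tau$. The right side equals $\gamma/\tau$ on $E$ and $1/\tau$ off $E$. Also, $\nu_\tau=0$ outside $f_\tau(X)$. Put $a(\tau)=|f_\tau(E)|>0$. Lemma~\ref{lem:variation} and Theorem~\ref{thm:kernel}, applied to $f_\tau(E)\subset f_\tau(X)$, yield
\[
\frac{\tau a'}{a}\le\log\frac{\pi\theta}{a}+\gamma.
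\]
Together with \eqref{eq:theta}, this gives
\begin{equation}\label{eq:monotone}
\frac{\mathrm d}{\mathrm d\tau}\Bigl(\tau\log\frac{a}{\pi\theta}\Bigr)
=\log\frac{a}{\pi\theta}+\frac{\tau a'}{a}-\gamma\le0.
\end{equation}
Comparing the values at $\tau=1$ and $\tau=\frac1K$, we obtain
\[
\log\frac{(K+1)|f(E)|}{K\pi}\le\frac1K\log\frac{(K+1)|E|}{\pi},
\]
which is \eqref{eq:claim}.

Now let $f\in\Sigma_K$ and $E\subset\D$, and write $|E|=\pi x$ and $|f(E)|=\pi y$. The choice $X=\ol\D$ proves \eqref{eq:main}, and hence bounds $y$ by the first expression in \eqref{eq:Lambda}. Next, $f^{-1}$ is principal and conformal outside the normalised set $f(\ol\D)$. By \eqref{eq:area-theorem}, $|f(\ol\D\setminus E)|\le\pi(1-y)$. Applying \eqref{eq:claim} to $f^{-1}$ and $f(\ol\D\setminus E)$ gives
\[
\frac{K+1}{K}(1-x)\le\bigl((K+1)(1-y)\bigr)^{\frac1K}.
\]
This bounds $y$ by the second expression in \eqref{eq:Lambda}. Hence $y\le\Lambda_K(x)$. Proposition~\ref{prop:sharp} below supplies the reverse inequality in \eqref{eq:profile}, and with it the value of $C(K)$.\qed

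\subsection{Sharpness}
We insert a simple laminate into a radial stretch. Laminates are a familiar source of extremal examples in this subject; see, for instance, \cite{Far}.

\begin{proposition}\label{prop:sharp}
Let $K>1$ and $0\le x\le1$. There are $K$-quasiconformal maps $f_j$ of $\C$, equal to the identity outside $\D$, and sets $E_j\subset\D$ such that $|E_j|=\pi x$ and $|f_j(E_j)|\to\pi\Lambda_K(x)$.
\end{proposition}

\begin{proof}
The cases $x=0$ and $x=1$ are trivial. It is enough to arrange $|E_j|\to\pi x$, because by \eqref{eq:main} a change of $E_j$ by a set of measure $o(1)$ changes $|f_j(E_j)|$ by $o(1)$.

Suppose first that $x=\frac1{K+1}$. Fix $1<L<K$ and $\eta\in C_c^\infty(\D)$ with $0\le\eta\le1$. Let $\omega$ be a $1$-periodic real Lipschitz function with $1+\omega'=L$ on $(0,\frac1{L+1})$ and $1+\omega'=\frac1L$ on $(\frac1{L+1},1)$. It exists because these values have mean $1$. Put
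\[
g(z)=z+\frac{\eta(z)\,\omega(n\re z)}{n},\qquad
G=\Bigl\{z\in\D:\ n\re z\in\Bigl(0,\frac1{L+1}\Bigr)+\mathbb Z\Bigr\}.
\]
Then $Dg=\operatorname{diag}\bigl(1+\eta\,\omega'(n\re z),1\bigr)+O(1/n)$ uniformly, and the first diagonal entry lies in $[\frac1L,L]$. For large $n$, the Lipschitz map $g$ is therefore strictly increasing on every horizontal line and has distortion at most $K$. It is the identity outside $\D$, so it is a $K$-quasiconformal homeomorphism. As $n\to\infty$,
\[
|G|\to\frac{\pi}{L+1},\qquad |g(G)|\to\frac1{L+1}\int_\D\bigl(1+(L-1)\eta\bigr)\dA.
\]
Let $\eta\uparrow\chi_\D$ and $L\uparrow K$. A diagonal sequence $(g_j,G_j)$ satisfies $|G_j|\to\frac{\pi}{K+1}$ and $|g_j(G_j)|\to\frac{\pi K}{K+1}$.

For $0<x<\frac1{K+1}$, put $r=\sqrt{(K+1)x}$, $E_j=rG_j$, and
\[
f_j(z)=\begin{cases}r^{\frac1K}g_j(z/r),&|z|\le r,\\ z|z|^{\frac1K-1},&r\le|z|\le1,\\ z,&|z|\ge1.\end{cases}
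\]
These maps are $K$-quasiconformal, $|E_j|\to\pi x$, and $|f_j(E_j)|\to r^{2/K}\frac{\pi K}{K+1}=\pi\Lambda_K(x)$.

Finally, let $\frac1{K+1}<x<1$. Then $x'=1-\Lambda_K(x)$ lies in $(0,\frac1{K+1})$, and $\Lambda_K(x')=1-x$. Take $(f_j,E_j)$ as above for $x'$. The sets $\D\setminus f_j(E_j)$ have areas tending to $\pi x$. Their images under $f_j^{-1}$ have areas tending to $\pi(1-x')=\pi\Lambda_K(x)$.
\end{proof}

\section{Two bounds for the Beurling transform}\label{sec:bounds}

In this section $E$ is a bounded set of positive measure and $\phi=|S\chi_E|$. Thus $\int_\C\phi^2\dA=|E|$.

\subsection{The truncated energy}
The following lemma is a standard form of partial balayage \cite{GS}. We include the derivation from Theorem~\ref{thm:obstacle}.

\begin{lemma}\label{lem:balayage}
For $0<t<1$ there is a bounded measurable set $F\supset E$ such that
\[
t|F|=|E|\qquad\text{and}\qquad S\chi_E=t\,S\chi_F\quad\text{a.e.\ on }\C\setminus F.
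\]
\end{lemma}

\begin{proof}
Choose $r$ with $E\subset B_r$ and put $R=r/\sqrt t$. Let $u$ be given by Theorem~\ref{thm:obstacle} for $B=B_{2R}$ and $q=t-\chi_E$. Let $U$ be the radial function that vanishes for $\rho=|z|\ge R$ and satisfies
\[
2\rho\,U'(\rho)=t\rho^2-\min\{\rho,r\}^2\qquad(0<\rho\le R).
\]
Then $U'\le0$ and $U'(R)=0$. So $U\ge0$, $U\in C^{1,1}$, and $\Delta U=t\chi_{B_R}-\chi_{B_r}\le q$. On $\{u>U\}$ we have $u>0$, and hence $\Delta(u-U)\ge0$. Therefore
\[
\int_B|\nabla(u-U)_+|^2\dA=-\int_B(u-U)_+\,\Delta(u-U)\dA\le0.
\]
Thus $u\le U$, and $u$ extends by zero to a compactly supported function in $W^{2,2}(\C)$.

Almost everywhere on $B\cap\{u=0\}$ we have $0=\Delta u\le t-\chi_E$. Since $t<1$, almost all of $E$ lies in $\{u>0\}$. With $F=E\cup\{u>0\}$, it follows that
\[
\Delta u=t\chi_F-\chi_E\quad\text{a.e.\ on }\C.
\]
Integration gives $t|F|=|E|$. Applying $S$ gives $tS\chi_F-S\chi_E=4S(u_{z\bar z})=4u_{zz}$, which vanishes a.e.\ outside $F$.
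\end{proof}

\begin{lemma}[First bound]\label{lem:energy}
For $0<t<1$,
\begin{equation}\label{eq:energy}
\int_{\C\setminus E}\min\{\phi,t\}^2\dA\le(2t-t^2)|E|.
\end{equation}
\end{lemma}

\begin{proof}
Let $F$ be as in Lemma~\ref{lem:balayage}. The integral over $F\setminus E$ is at most $t^2(|F|-|E|)=(t-t^2)|E|$. The integral over $\C\setminus F$ is at most $t^2\|S\chi_F\|_2^2=t^2|F|=t|E|$.
\end{proof}

\begin{remark}\label{rem:L}
Inequality \eqref{eq:energy} is also the quasiconvexity inequality of \cite{Gue,Aga} at the zero matrix, applied to a gradient whose conformal part is $\chi_E/t$.
\end{remark}

\subsection{The weighted bound}

\begin{proposition}[Second bound]\label{prop:weighted}
Let $\gamma>0$, $\theta=\frac1{1+\gamma}$ and $0<\lambda\le\theta$. For every set $A\supset E$ of finite measure,
\begin{equation}\label{eq:weighted}
\gamma\int_E\phi\dA+\int_{A\setminus E}\phi\dA+\frac1{2\lambda}\int_{\C\setminus A}\min\{\phi,\lambda\}^2\dA
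\le\frac\lambda2|A|+|E|\Bigl(\log\frac\theta\lambda+\gamma\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
For $s\ge0$ put
\begin{equation}\label{eq:P}
P(s)=\int_\lambda^\theta\frac{\min\{s,t\}^2}{2t^2}\dd t+\frac{s^2}{2\theta}.
\end{equation}
By Lemma~\ref{lem:P}, $P(s)\ge s-\frac\lambda2$ and $P(s)\ge\frac1{2\lambda}\min\{s,\lambda\}^2$. The left side of \eqref{eq:weighted} is therefore at most
\begin{equation}\label{eq:weighted-step}
\gamma\int_E\phi\dA+\frac\lambda2\bigl(|A|-|E|\bigr)+\int_{\C\setminus E}P(\phi)\dA.
\end{equation}
Tonelli's theorem, Lemma~\ref{lem:energy} and $\int_\C\phi^2\dA=|E|$ give
\[
\int_{\C\setminus E}P(\phi)\dA\le|E|\Bigl(\log\frac\theta\lambda-\frac{\theta-\lambda}2\Bigr)+\frac1{2\theta}\Bigl(|E|-\int_E\phi^2\dA\Bigr).
\]
On $E$ we use $\gamma\phi-\frac{\phi^2}{2\theta}\le\frac{\gamma^2\theta}2=\frac{(1-\theta)^2}{2\theta}$. Hence \eqref{eq:weighted-step} is at most
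\[
\frac\lambda2|A|+|E|\Bigl(\log\frac\theta\lambda+\frac{1-\theta^2+(1-\theta)^2}{2\theta}\Bigr).
\]
The last fraction equals $\frac{1-\theta}\theta=\gamma$.
\end{proof}

For Section~\ref{sec:unbounded} we record a consequence that involves only the area of $A$.

\begin{corollary}\label{cor:restricted}
If $A\supset E$ has finite measure, then $\int_A\phi\dA\le|E|\log\dfrac{\ee|A|}{|E|}$.
\end{corollary}

\begin{proof}
Put $s=|A|/|E|$. If $s\ge2$, take $\gamma=1$ and $\lambda=1/s$ in \eqref{eq:weighted}. This gives the bound $|E|(\log s+\frac32-\log2)$, and $\log2>\frac12$. If $1\le s<2$, the Cauchy--Schwarz inequality gives the bound $|E|\sqrt s$. Here $\sqrt s\le1+\log s$, since equality holds at $s=1$ and $\frac1{2\sqrt s}\le\frac1s$ on $[1,2]$.
\end{proof}

\section{Proof of the infinitesimal bound}\label{sec:kernel}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Let $\psi(z)=z+O(1/z)$ map $\{|z|>1\}$ conformally onto $\C\setminus X$. For large $R$ we apply Proposition~\ref{prop:weighted} with
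\[
A=\C\setminus\psi(\{|z|>R\}),\qquad\lambda=\frac{|E|}{\pi R^2}\le\theta.
\]
By \eqref{eq:area-theorem}, the right side of \eqref{eq:weighted} is at most
\begin{equation}\label{eq:right}
\frac{|E|}2+2|E|\log R+|E|\Bigl(\log\frac{\pi\theta}{|E|}+\gamma\Bigr).
\end{equation}
We show that the integrals over $\C\setminus X$ absorb the first two terms.

The function $S\chi_E$ is holomorphic outside $X$, and
\begin{equation}\label{eq:expansion}
S\chi_E(w)=-\frac{|E|}{\pi w^2}\bigl(1+O(1/w)\bigr)\qquad(w\to\infty).
\end{equation}
Hence $H(z)=z^2\psi'(z)^2\,S\chi_E(\psi(z))$ is holomorphic in $\{|z|>1\}\cup\{\infty\}$, with $|H(\infty)|=|E|/\pi$. The mean of $|H|$ over each circle $|z|=\rho>1$ is at least this value. Therefore
\begin{equation}\label{eq:annulus}
\int_{A\setminus X}\phi\dA=\int_{1<|z|\le R}\frac{|H(z)|}{|z|^2}\dA(z)\ge2|E|\log R.
\end{equation}
Uniformly for $|z|>R$, we have $|\psi'(z)|=1+O(1/R)$, and \eqref{eq:expansion} gives
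\[
\min\{\phi(\psi(z)),\lambda\}=\frac{\lambda R^2}{|z|^2}\bigl(1+O(1/R)\bigr).
\]
Since $\int_{|z|>R}|z|^{-4}\dA=\pi/R^2$, it follows that
\begin{equation}\label{eq:tail}
\frac1{2\lambda}\int_{\C\setminus A}\min\{\phi,\lambda\}^2\dA=\frac{\pi\lambda R^2}2\bigl(1+O(1/R)\bigr)=\frac{|E|}2+O(1/R).
\end{equation}
Substitute \eqref{eq:right}, \eqref{eq:annulus} and \eqref{eq:tail} into \eqref{eq:weighted}, and let $R\to\infty$. This proves \eqref{eq:kernel}.
\end{proof}

\section{Mappings of unbounded distortion}\label{sec:unbounded}

\subsection{Proof of Theorem~\ref{thm:general}}
We first estimate the image of a set that carries all of the dilatation. This is a variable distortion form of the estimate from \cite{GR,EH} quoted in the introduction.

\begin{lemma}\label{lem:support}
Let $f$ be principal and quasiconformal, with $\mu_f=0$ outside a bounded measurable set $A$. Then $|f(A)|\le2\int_AK_f\dA$.
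\end{lemma}

\begin{proof}
By \eqref{eq:principal} and the isometry, $\int_A|f_z-1|^2\dA\le\int_A|f_{\bar z}|^2\dA$. Expanding the square gives $|f(A)|+|A|\le2\int_A|f_z|\dA$. Since $4|f_z|^2=(K_f+2+K_f^{-1})J_f$, the Cauchy--Schwarz inequality yields
\[
\bigl(|f(A)|+|A|\bigr)^2\le|f(A)|\Bigl(2|A|+\int_A(K_f+K_f^{-1})\dA\Bigr).
\]
Hence $|f(A)|\le\int_A(K_f+K_f^{-1})\dA\le2\int_AK_f\dA$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose first that $f$ is principal and quasiconformal with $K_f\le\KK$, and that $|E|>0$. For $0\le\tau\le1$ put
\[
K_\tau=\max\{1,\tau K_f\},\qquad
\mu_\tau=\frac{K_\tau-1}{K_\tau+1}\,\frac{\mu_f}{|\mu_f|},\qquad
A_\tau=E\cup\{\tau K_f>1\},
\]
with $\mu_\tau=0$ where $\mu_f=0$. Then $f_0=\mathrm{id}$ and $f_1=f$. Since $K_f$ is bounded, Lemma~\ref{lem:variation} applies. The function $a(\tau)=|f_\tau(E)|$ is positive and Lipschitz on $[0,1]$, so $\tau\log a(\tau)$ is Lipschitz too.

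For all but countably many $\tau\in(0,1)$, the set $\{\tau K_f=1\}$ is null, and then $\dot\mu_\tau$ exists a.e. For these $\tau$, \eqref{eq:speed} gives $2|\nu_\tau|\le\tau^{-1}\chi_{f_\tau(A_\tau)}$. By Lemma~\ref{lem:variation} and Corollary~\ref{cor:restricted},
\[
\tau a'\le\int_{f_\tau(A_\tau)}|S\chi_{f_\tau(E)}|\dA\le a\log\frac{\ee|f_\tau(A_\tau)|}{a}.
\]
Equivalently,
\begin{equation}\label{eq:second-monotone}
\frac{\mathrm d}{\mathrm d\tau}\bigl(\tau\log a\bigr)\le\log\bigl(\ee|f_\tau(A_\tau)|\bigr).
\end{equation}
The coefficient $\mu_\tau$ vanishes outside $A_\tau$, so Lemma~\ref{lem:support} gives
\[
|f_\tau(A_\tau)|\le2\int_{A_\tau}K_\tau\dA\le2\Bigl(|E|+\tau\int_{\{\KK>1/\tau\}}\KK\dA\Bigr).
\]
Integrating \eqref{eq:second-monotone} over $(0,1)$ and substituting $\tau=1/t$ proves \eqref{eq:general}.

Now let $f\in\Pc(\KK)$, with approximating maps $f_n$, and let $V\subset\D$ be open. By stability of the topological degree, every compact subset of $f(V)$ lies in $f_n(V)$ for large $n$. Thus $|f(V)|\le\liminf|f_n(V)|$, and \eqref{eq:general} holds for $V$. For measurable $E$, choose open sets $V_j$ with $E\subset V_j\subset\D$ and $|V_j|\downarrow|E|$. The integrands in \eqref{eq:general} decrease with $j$ and are bounded above by a constant multiple of $t^{-2}$. Monotone convergence completes the proof.
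\end{proof}

\subsection{Comparison with radial maps}
For a nonincreasing function $\sigma:[1,\infty)\to[0,\infty)$ and $a>0$, put
\begin{equation}\label{eq:Psi}
\Psi_\sigma(a)=\exp\int_1^\infty\log\max\{a,\sigma(t)\}\,\frac{\dd t}{t^2}.
\end{equation}

\begin{proposition}\label{prop:tails}
\textup{(a)} Suppose that $|\{\KK>t\}|\le\sigma(t)$ and $\int_t^\infty\sigma(s)\dd s\le c\,t\sigma(t)$ for all $t\ge1$. Then, for $f\in\Pc(\KK)$ and $E\subset\D$ of positive measure,
\[
|f(E)|\le2\ee(2+c)\,\Psi_\sigma(|E|).
\]
\textup{(b)} Suppose that $\KK(z)=\kappa(|z|)$ for $0<|z|<1$, with $\kappa$ nonincreasing, and let $\sigma(t)=|\{\KK>t\}|$. For every $0<r<1$ there is $f\in\Pc(\KK)$ with $|f(B_r)|=\Psi_\sigma(|B_r|)$.
\end{proposition}

\begin{proof}
(a) We have
\[
\frac1t\int_{\{\KK>t\}}\KK\dA=|\{\KK>t\}|+\frac1t\int_t^\infty|\{\KK>s\}|\dd s\le(1+c)\sigma(t).
\]
The argument of the logarithm in \eqref{eq:general} is therefore at most $(2+c)\max\{|E|,\sigma(t)\}$. Now use $\int_1^\infty t^{-2}\dd t=1$.

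(b) The radial map
\begin{equation}\label{eq:radial}
f_\kappa(z)=\frac z{|z|}\exp\Bigl(-\int_{|z|}^1\frac{\dd s}{s\kappa(s)}\Bigr)\qquad(0<|z|\le1)
\end{equation}
has distortion $\kappa(|z|)$. Take $f=f_\kappa$ on $r\le|z|\le1$, and extend it by a similarity on $B_r$ and by the identity outside $\D$. This map is quasiconformal and $K_f\le\KK$. Lemma~\ref{lem:radial} gives the value of $|f(B_r)|$.
\end{proof}

\subsection{Exponentially integrable distortion}

\begin{proof}[Proof of Corollary~\ref{cor:david}]
By Theorem~\ref{thm:david}, $f\in\Pc(\KK)$. By Chebyshev's inequality, Proposition~\ref{prop:tails}(a) applies with $\sigma(t)=M\ee^{-pt}$ and $c=1/p$. Since $M\ge\pi\ee^p$, the number $T=\frac1p\log\frac M{|E|}$ is at least $1$. Hence
\[
\log\Psi_\sigma(|E|)=\log M-p\int_1^\infty\min\{t,T\}\frac{\dd t}{t^2}=\log M-p\log(\ee T),
\]
which proves \eqref{eq:david}.

For optimality, put $\ell=\log(\ee/r)$ and
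\begin{equation}\label{eq:example}
\kappa(r)=\max\Bigl\{1,\frac2p(\ell-\log\ell)\Bigr\}\qquad(0<r\le1).
\end{equation}
Then $\ee^{p\kappa}\le\ee^p+\ee^2r^{-2}\ell^{-2}$ is integrable on $\D$. Since $\int_0^1\frac{\mathrm ds}{s\kappa(s)}=\infty$, the map \eqref{eq:radial} extends to a principal homeomorphism. It lies in $W^{1,1}_{\mathrm{loc}}$ because $|Df_\kappa|=|f_\kappa|/r\le1/r$ in $\D$. Moreover,
\[
\int_r^1\frac{2\dd s}{s\kappa(s)}\le p\int_1^\ell\frac{\dd u}{u-\log u}\le p\log\ell+O(1).
\]
Thus $|f_\kappa(B_r)|\ge c_p\,\ell^{-p}$ with $c_p>0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:regularity}]
The assertion is local. After a similarity we may assume $\ol\D\subset\Omega$ and prove integrability on $B_{1/2}$. Put $\KK=K_f$ on $\D$. By Theorem~\ref{thm:david}, $f=\varphi\circ g$ in $\D$, where $g$ is principal and $\varphi'$ is bounded on $g(B_{1/2})$. Where $|Df|\le1$, both functions in \eqref{eq:regularity} are integrable, because every power of $\KK$ is. Elsewhere $|Df|\le C|Dg|$, and the second function is increasing in $|Df|$ for large values. It is therefore enough to treat $g$, with $\KK$ in place of $K_f$.

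We have $|Dg|^2=\KK J_g$, and $\int_EJ_g\dA\le|g(E)|$ as for any planar Sobolev homeomorphism. Below, $C$ is independent of $j\ge1$. The set $E_j=\{2^j<\KK\le2^{j+1}\}$ has area at most $M\ee^{-p2^j}$. By \eqref{eq:david}, $\int_{E_j}J_g\dA\le C2^{-jp}$. Hence
\[
\int_{E_j}\frac{|Dg|^2\KK^{p-1}}{\log^{1+\varepsilon}(\ee+\KK)}\dA\le\frac{C2^{jp}}{j^{1+\varepsilon}}\int_{E_j}J_g\dA\le\frac C{j^{1+\varepsilon}}.
\]
On $\{\KK\le2\}$ the integrand is at most $CJ_g$. This proves the first assertion.

Next let $G_j=\{z\in\D:2^j<\log|Dg(z)|\le2^{j+1}\}$. Since $Dg\in L^1(\D)$, we have $|G_j|\le C\ee^{-2^j}$, and \eqref{eq:david} gives $\int_{G_j}J_g\dA\le C2^{-jp}$. Splitting $G_j$ according to whether $p\KK\le5\cdot2^j$, we get
\[
\int_{G_j}|Dg|^2\dA\le\frac{5\cdot2^j}p\int_{G_j}J_g\dA+\ee^{4\cdot2^j}M\ee^{-5\cdot2^j}\le C2^{j(1-p)}.
\]
On $G_j$, the factor multiplying $|Dg|^2$ in the second function is at most $C2^{j(p-1)}j^{-1-\varepsilon}$. Summation over $j$ proves the second assertion.

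For the map given by \eqref{eq:radial} and \eqref{eq:example}, we have $c\,\ell^{-p}r^{-2}\le|Df_\kappa|^2\le r^{-2}$. Near the origin, both $\kappa$ and $\log|Df_\kappa|$ are comparable to $\ell$. When $\varepsilon=0$, both integrals are therefore bounded below by a positive multiple of $\int^\infty\frac{\mathrm d\ell}{\ell\log\ell}=\infty$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:tails}(a) applies whenever $\sigma>0$ and $t^2\sigma(t)$ is eventually nonincreasing. For example, suppose that $\exp\bigl(p\KK/\log(\ee+\KK)\bigr)$ has integral $M<\infty$ over $\D$, and take $\sigma(t)=M\exp\bigl(-pt/\log(\ee+t)\bigr)$. For small $|E|$ we have $\sigma(t)\ge|E|$ on $[1,T]$, where $T=\frac1p\log\frac M{|E|}$. Hence $\Psi_\sigma(|E|)\le M\exp\bigl(-p\int_1^T\frac{\mathrm dt}{t\log(\ee+t)}\bigr)$, and every $f\in\Pc(\KK)$ satisfies $|f(E)|\le C\bigl(\log\log(1/|E|)\bigr)^{-p}$.
\end{remark}

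\appendix
\section{Elementary identities and inequalities}

\begin{lemma}\label{lem:P}
Let $0<\lambda\le\theta$ and let $P$ be defined by \eqref{eq:P}. For $s\ge0$,
\[
P(s)\ge s-\frac\lambda2\qquad\text{and}\qquad P(s)\ge\frac{\min\{s,\lambda\}^2}{2\lambda}.
\]
\end{lemma}

\begin{proof}
Evaluating the integral gives
\[
P(s)-s+\frac\lambda2=\begin{cases}\frac{(s-\lambda)^2}{2\lambda},&0\le s\le\lambda,\\[2pt] 0,&\lambda\le s\le\theta,\\[2pt] \frac{(s-\theta)^2}{2\theta},&s\ge\theta.\end{cases}
\]
This proves the first inequality. The second holds because $P(s)=\frac{s^2}{2\lambda}$ on $[0,\lambda]$ and $P$ is increasing.
\end{proof}

\begin{lemma}\label{lem:radial}
Let $\kappa:(0,1)\to[1,\infty)$ be nonincreasing and put $\sigma(t)=|\{z\in\D:\kappa(|z|)>t\}|$. For $0<r<1$,
\[
\Psi_\sigma(\pi r^2)=\pi\exp\Bigl(-\int_r^1\frac{2\dd s}{s\kappa(s)}\Bigr).
\]
\end{lemma}

\begin{proof}
Apart from an endpoint, the set $\{s\in(r,1):\kappa(s)\le t\}$ is the interval on which $\max\{\pi r^2,\sigma(t)\}<\pi s^2<\pi$. By Tonelli's theorem,
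\[
\int_r^1\frac{2\dd s}{s\kappa(s)}=\int_r^1\int_{\kappa(s)}^\infty\frac{\dd t}{t^2}\,\frac{2\dd s}s
=\int_1^\infty\log\frac\pi{\max\{\pi r^2,\sigma(t)\}}\,\frac{\dd t}{t^2}.\qedhere
\]
\end{proof}

\section{Table of notation}

\begin{center}\small
\begin{tabular}{lll}
\toprule
Symbol & Meaning & Defined in\\
\midrule
$\Sigma_K$ & principal $K$-quasiconformal maps, conformal outside $\ol\D$ & \S\ref{subsec:result}\\
$C(K)$, $\Lambda_K$ & best constant and extremal area function & \eqref{eq:C}, \eqref{eq:Lambda}\\
$\KK$, $\Pc(\KK)$ & majorant of the distortion and its class of maps & \S\ref{subsec:result}\\
$X$, $\psi$ & normalised compact set and its exterior map & \S\ref{subsec:qc}\\
$S$, $\phi$ & Beurling transform and $|S\chi_E|$ & \S\ref{subsec:beltrami}, \S\ref{sec:bounds}\\
$a(\tau)$, $\nu_\tau$ & area along a path and direction in the image plane & Lem.~\ref{lem:variation}\\
$\gamma$, $\theta$ & relative speed on $E$, and $1/(1+\gamma)$ & Thm.~\ref{thm:kernel}\\
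$\sigma$, $\Psi_\sigma$ & distribution bound and radial area function & \eqref{eq:Psi}\\
\bottomrule
\end{tabular}
\end{center}

\end{document}
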